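# Extending Upward Drawings with Few Crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well the number of crossings can be minimized in an upward drawing of an $n$-vertex directed graph whose vertices have prescribed $y$-coordinates. This is the optimization version of Upward Planarity Extension in the tractable case in which only the vertices are predrawn, all at distinct heights. It is also the crossing minimization step of layered graph drawing. We obtain three main results.

- First, for every $\varepsilon>0$, the problem is NP-hard to approximate within $n^{1-\varepsilon}$, even for trees on three levels. The exponent is optimal, since a ratio of $O(n\sqrt{\log n})$ can be achieved for all instances.
- Second, the problem is W[1]-hard with respect to the number of crossings, unlike the ordinary crossing number.
- Finally, on two levels there is a randomized $O(\sqrt{\log n})$-approximation for all graphs. The same method approximates Minimum Linear Arrangement within $O(\sqrt{\log n})$, improving the $O(\sqrt{\log n}\log\log n)$ ratio of Charikar et al. and of Feige and Lee.

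## 1 Introduction

A partial drawing of a graph often cannot be completed without crossings, and one then wants a completion with as few crossings as possible. For undirected graphs both questions have good answers. Planar extensibility can be tested in linear time [5], and extensibility with at most $c$ crossings is fixed-parameter tractable in $c$ [23], as is the crossing number itself [22].

For directed graphs one asks for *upward* drawings, in which every edge rises monotonically from its tail to its head. Da Lozzo, Di Battista, and Frati [12] introduced the Upward Planarity Extension problem and proved it NP-complete in very restricted settings; see [6, 26] for the related problems on level graphs and [10] for a parameterized algorithm. They also isolated a case that is tractable for *every* graph. If the partial drawing consists of all the vertices, at distinct heights, and of no edge, then extensibility amounts to level planarity and can be decided in $O(n\log n)$ time.

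We ask what can be done when this test fails. The **Upward Crossing Extension** (UCE) problem takes such a partial drawing, with the tail of each edge below its head, and asks for an upward extension with the fewest crossings. It is a special case of the **Level Crossing Minimization** (LCM) problem, in which only the $y$-coordinates, called *levels*, are prescribed, and several vertices may share a level. LCM is the crossing reduction step of the framework of Sugiyama, Tagawa, and Toda [32], the standard method for drawing directed graphs since 1981.

**Related problems.** Crossing minimization is NP-hard on two levels [21], and for trees on many levels [24]. If there are two levels and the order of one is prescribed, constant ratios are achievable [15, 28]. If both are free, the optimum is the *bipartite crossing number*. Shahrokhi, Sýkora, Székely, and Vrťo [31] related it to Minimum Linear Arrangement (MLA) and obtained a logarithmic ratio for a class of nearly regular graphs. For MLA, the best ratio we know of is $O(\sqrt{\log n}\log\log n)$ [9, 16].

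We are not aware of a polylogarithmic ratio for all two-level graphs, nor of a polynomial inapproximability bound for more levels. Dujmović et al. [13] proved fixed-parameter tractability in the number of crossings *plus* the number of levels. Fomin et al. [18] gave subexponential algorithms and lower bounds for fixed numbers of levels.

**Our contributions.** We determine the polynomial order of the best approximation ratio for every number of levels. Unless NP has randomized polynomial-time algorithms, it is $n^{o(1)}$ for two levels and $n^{1\pm o(1)}$ for three or more.

First, in Section 3, we prove that LCM is NP-hard to approximate within $n^{1-\varepsilon}$, even for trees on three levels (Theorem 1). The same bound holds for UCE, which is moreover W[1]-hard in the number of crossings (Theorem 2). Hence the number of levels cannot be dropped from the parameter in [13], unless FPT = W[1].

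Second, in Section 4, we give an $O(\sqrt{\log n})$-approximation for all two-level graphs (Theorem 4). The key fact is that the optimum of a linear arrangement problem does not change if the linear order is replaced by an arbitrary tournament. This also improves the ratio for MLA (Corollary 2), and any further improvement for two levels would carry over to MLA (Theorem 5). For the extension of partial two-level drawings we obtain the ratio $O(\log^{3/2}n)$ (Theorem 6).

Finally, in Section 5, we give an $O(n\sqrt{\log n})$-approximation for all instances (Theorem 7).

## 2 Preliminaries

All graphs are simple. A *level graph* is a pair $(G,y)$, where $y:V(G)\to\mathbb R$ takes different values on adjacent vertices. Edges are directed upwards, and only the relative order of the values matters.

A *level drawing* places the vertices at distinct points, each vertex $v$ at height $y(v)$. It draws each edge as a $y$-monotone polygonal line that avoids all other vertices, so that any two edges share finitely many points. A *crossing* is a pair of edges together with a common interior point. We denote by $\operatorname{lcr}(G,y)$ the minimum number of crossings in a level drawing.

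A *randomized $\rho$-approximation* runs in polynomial time and, with probability at least $1/2$, returns a solution whose cost is at most $\rho$ times the optimum. The probability can be amplified by repetition.

### 2.1 Tournaments and Equations

A *tournament* on a set $V$ selects, for any two distinct elements $u,v$, exactly one of the relations $u\to v$ and $v\to u$. We write $P(v)=\{u:u\to v\}$ and $S(v)=\{u:v\to u\}$. Linear orders are the transitive tournaments.

We encode a tournament by one Boolean variable per pair. The literal $x_{uv}$ means $u\to v$, and $x_{vu}$ is its negation. We use the following result on Min UnCut and Min 2CNF Deletion.

**Theorem A** (Agarwal, Charikar, Makarychev, and Makarychev [1]). *Consider a multiset of constraints on $N$ Boolean variables, each being an equation between two literals or a disjunction of two literals. Minimizing the number of violated constraints admits a randomized $O(\sqrt{\log N})$-approximation.*

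### 2.2 Simplifications

A level graph is *proper* if every edge joins consecutive levels. Subdividing each edge at every level it passes makes a level graph proper. This does not change $\operatorname{lcr}$, as crossings can be moved off the level lines by a small perturbation.

In a proper level graph, two edges between the same two levels must cross if their four end-vertices are distinct and appear in opposite orders on the two levels. In a straight-line drawing no other pairs cross. Hence, for proper level graphs, it suffices to consider straight-line drawings, and only the orders along the levels matter.

**Lemma 1.** *Consider an instance of UCE with graph $G$ and heights $y$. Every level drawing of $(G,y)$ can be turned into an upward extension of the partial drawing with the same crossings. In particular, the optimum of the instance is $\operatorname{lcr}(G,y)$.*

*Proof.* As the heights are distinct, there is a continuous piecewise linear function $\varphi$ such that $(x,y)\mapsto(x+\varphi(y),y)$ takes each vertex to its prescribed point. This map is a homeomorphism that preserves heights. Conversely, every upward extension is a level drawing. ∎

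## 3 Complexity of the LCM and UCE Problems

We start with three levels.

**Theorem 1.** *Let $0<\varepsilon<1$. Given an integer $c\ge1$ and a proper level graph $(G,y)$ with three levels, where $G$ is an $n$-vertex tree, it is NP-hard to distinguish $\operatorname{lcr}(G,y)\le c$ from $\operatorname{lcr}(G,y)>c\,n^{1-\varepsilon}$.*

*Proof.* We reduce from Bandwidth on trees, which is NP-complete [20]. The input is a tree $F$ with $N$ vertices and an integer $B$ with $1\le B<N$. The question is whether some bijection $\pi:V(F)\to\{1,\dots,N\}$ satisfies $|\pi(u)-\pi(v)|\le B$ for every edge $uv$.

Call the levels *bottom*, *middle*, and *top*. An *upper arc* is a path of length two that joins two middle vertices through a top vertex of degree two. A *lower arc* is defined in the same way with a bottom vertex. Let $M=(33N^5)^{\lceil1/\varepsilon\rceil}$. The graph $G$ is constructed as follows.

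- For each $v\in V(F)$ there are three middle vertices: a *center* $c_v$ and two *guards*. Each of the two guards is joined to $c_v$ by an upper arc.
- Each center has $M$ leaves on the bottom level, and each guard has $M$ leaves on the top level.
- For each $uv\in E(F)$, the centers $c_u$ and $c_v$ are joined by a *thread*. This is a path with new internal vertices, formed by $B$ lower arcs alternating with $B-1$ upper arcs.

Since $F$ is a tree, so is $G$. There are at most $2N^2$ arcs, and $n\le4NM$. Set $c=8N^4$. Then $c\,n^{1-\varepsilon}\le32N^5M^{1-\varepsilon}<M$.

Given an order of the middle level, an arc *spans* the vertices that lie strictly between its ends. The order is *admissible* if no upper arc spans a guard and no lower arc spans a center.

**Claim 1.** *If an admissible order exists, then $\operatorname{lcr}(G,y)\le c$. Otherwise, $\operatorname{lcr}(G,y)\ge M$.*

*Proof.* Place the middle vertices at consecutive integer $x$-coordinates, in an admissible order. Give each leaf an $x$-coordinate within $1/8$ of that of its neighbor. Give the internal vertex of each arc an $x$-coordinate within $1/8$ of the average of its ends. In the resulting straight-line drawing no edge incident to a leaf is crossed. There are at most $4N^2$ other edges, hence at most $c$ crossings.

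Now suppose that, in some drawing, an upper arc $(u,t,v)$ spans a guard $g$, with $u$ to the left of $g$. Let $\ell$ be a leaf of $g$. The edge $g\ell$ crosses $ut$ if $\ell$ is to the left of $t$, and it crosses $vt$ otherwise. This gives $M$ crossings. The case of a lower arc spanning a center is symmetric. ∎

**Claim 2.** *An admissible order exists if and only if $F$ has bandwidth at most $B$.*

*Proof.* Consider an admissible order. No guard lies between $c_v$ and either of its own guards. These are therefore the nearest guard to the left of $c_v$ and the nearest guard to its right. It follows that there is a guard between any two centers, as otherwise they would have the same guards.

Let $\pi$ be the order of the centers, let $uv\in E(F)$, and let $j=|\pi(u)-\pi(v)|$. Choose one guard in each of the $j$ gaps between consecutive centers from $c_u$ to $c_v$. Each chosen guard is spanned by an arc of the thread of $uv$, and this must be a lower arc. No lower arc spans two chosen guards, since it would span a center. Hence $j\le B$.

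Conversely, let $\pi$ have bandwidth at most $B$. Arrange the triples (guard, center, guard) according to $\pi$. Consider a thread with middle vertices $z_0,\dots,z_{2B-1}$, where $z_0$ is its left end. Let $d_0=z_0,d_1,\dots,d_j=z_{2B-1}$ be the centers from one end to the other, so that $j\le B$.

For $1\le i<j$, insert $z_{2i-1}$ between $d_i$ and its left guard, and insert $z_{2i}$ between $d_i$ and its right guard. Insert the remaining vertices $z_{2j-1},\dots,z_{2B-2}$ between $d_j$ and its left guard. The lower arcs, from $z_{2i-2}$ to $z_{2i-1}$, span no center. The upper arcs, from $z_{2i-1}$ to $z_{2i}$, span no guard. Doing this for every thread yields an admissible order. ∎

The two claims prove the theorem. ∎

We next turn to vertices at distinct heights. The positive instances of the following reduction have very few crossings.

**Theorem 2.** *Let $0<\varepsilon<1$. Given an integer $c\ge1$ and an $n$-vertex instance of UCE, it is NP-hard, and W[1]-hard with respect to $c$, to distinguish whether the optimum is at most $c$ or larger than $c\,n^{1-\varepsilon}$. Under the Exponential Time Hypothesis (ETH), this cannot be done in $f(c)\,n^{o(\sqrt c)}$ time for any computable $f$.*

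*Proof.* We reduce from Grid Tiling with $\le$. The input consists of non-empty sets $S_{a,b}\subseteq\{1,\dots,N\}^2$, for $1\le a,b\le k$. One has to choose pairs $(p_{a,b},q_{a,b})\in S_{a,b}$ such that
$$p_{a,b}\le p_{a+1,b}\qquad\text{and}\qquad q_{a,b}\le q_{a,b+1}$$
whenever the indices are in range. By a polynomial-time parameterized reduction from Clique, this problem is NP-hard and W[1]-hard in $k$, and under ETH it has no $f(k)N^{o(k)}$-time algorithm; see [27] and [11, Chapter 14].

An *option* is a tuple $o=(a,b,p,q)$ with $(p,q)\in S_{a,b}$. Let $t\ge k^2$ be the number of options. Let $r(o)\in\{1,\dots,t\}$ be the rank of $o$ in the lexicographic order by $(p,a,b,q)$. An *$o$-edge* is an edge from height $r(o)-1/3$ to height $r(o)+1/3$. We first define a level graph $G_0$ with three kinds of parts.

- *Walls.* These are disjoint monotone paths $W_0,\dots,W_{k+1}$ from height $-k-3$ to height $t+k+1$. For $1\le b\le k$, the wall $W_b$ contains an $o$-edge for every option $o$ with second entry $b$.
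- *Links.* For $0\le b\le k$, an edge joins a vertex of $W_b$ at height $-k-2$ to a vertex of $W_{b+1}$ at height $-k-1$.
- *Threads.* For $1\le a\le k$, the thread $Z_a$ is a path that alternately descends and ascends between *peaks* at height $t+a$ and *valleys* at height $a-k-1$. It starts at a peak on $W_0$, ends at a valley on $W_{k+1}$, and has new internal vertices. Each descent is a single edge. There is one ascent for every option $o$ with first entry $a$; it has three edges, the second of which is an $o$-edge. The ascents appear along $Z_a$ in the lexicographic order by $(q,b,p)$.

Thus every option $o$ has exactly two $o$-edges, one on a wall and one on a thread. We call these edges *light* and all the others *heavy*. Perturb all heights by less than $1/10$ so that they become distinct. Light edges of different options still have disjoint vertical ranges.

The level graph $(G,y)$ is obtained by replacing each heavy edge with $2M$ monotone paths of length two, whose internal vertices have new, distinct heights. By Lemma 1, any choice of $x$-coordinates turns it into an instance of UCE with optimum $\operatorname{lcr}(G,y)$.

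We have $n\le\gamma tM$ for an absolute integer constant $\gamma$. Set $c=k^2$ and $M=(\gamma t^2+1)^{\lceil1/\varepsilon\rceil}$, so that $c\,n^{1-\varepsilon}<M$.

**Claim 3.** *If the tiling instance is positive, then $\operatorname{lcr}(G,y)\le k^2$.*

*Proof.* Let $o_{a,b}$ be the options of a solution. Then $r(o_{1,b})<\dots<r(o_{k,b})$ for every $b$. Further, the ascents of $o_{a,1},\dots,o_{a,k}$ appear in this order along $Z_a$.

Draw $W_b$ on the line $x=b$ and draw the links as segments. We draw each thread as the graph of a function of $x\in[0,k+1]$, thinking of $x$ as time. At time $b\in\{1,\dots,k\}$, the thread $Z_a$ is on its $o_{a,b}$-edge, at height $r(o_{a,b})$. Between times $b$ and $b+1$ there are three phases.

1. All threads rise simultaneously and linearly to their next peaks.
2. For $a=1,\dots,k$ in turn, $Z_a$ advances to the valley at which the ascent of $o_{a,b+1}$ starts, while the other threads wait.
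3. All threads rise simultaneously and linearly to the heights $r(o_{a,b+1})$.

For $b=0$ we omit Phase 1. For $b=k$ we omit Phase 3, and Phase 2 takes each thread to its last vertex.

The heights of $Z_1,\dots,Z_k$ form a strictly increasing sequence at all times. In Phases 1 and 3 this holds at the beginning and at the end, hence throughout. While $Z_a$ moves in Phase 2, the threads with smaller index wait in valleys that are lower than all of $Z_a$, and those with larger index wait at peaks that are higher than all of $Z_a$.

Waiting produces horizontal segments. We tilt each of them slightly, making it part of an adjacent edge. The result is a level drawing of $G_0$ with exactly $k^2$ crossings, all between light edges. The paths replacing a heavy edge can be drawn close to it without further crossings. ∎

**Claim 4.** *If $\operatorname{lcr}(G,y)<M$, then the tiling instance is positive.*

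*Proof.* In an optimal drawing fewer than $2M$ edges are crossed, so each heavy edge has an uncrossed replacement path. Keeping one such path for each heavy edge gives a level drawing of $G_0$ in which every crossing is between the two $o$-edges of some option $o$. In particular, the walls are pairwise disjoint, and so are the threads.

All walls traverse the strip between heights $-k-5/2$ and $t+k+1/2$, whose interior contains all links and threads. No wall lies between $W_b$ and $W_{b+1}$, as it would cross their link. Up to a reflection, the walls thus appear in the order $W_0,\dots,W_{k+1}$. Each thread meets $W_0$ and $W_{k+1}$ only at its ends. Hence it lies between them and crosses every other wall.

Let $o_{a,b}=(a,b,p_{a,b},q_{a,b})$ be the option at which $Z_a$, traversed from $W_0$, first meets $W_b$. The thread reaches $W_b$ before it reaches $W_{b+1}$, so $q_{a,b}\le q_{a,b+1}$.

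Now fix $b$. The initial parts of the threads, up to their first points on $W_b$, are disjoint curves from $W_0$ to $W_b$. They lie in the disk bounded by these two walls and by the two sides of the strip. Hence they end in the same vertical order in which they start. This gives $r(o_{a,b})<r(o_{a+1,b})$, and thus $p_{a,b}\le p_{a+1,b}$. ∎

The reduction takes polynomial time and $c=k^2$, so all three statements follow. ∎

Subdividing the edges gives the following.

**Corollary 1.** *LCM is W[1]-hard with respect to the number of crossings, even for proper level graphs.*

## 4 Two-Level Graphs

In this section we first solve a linear arrangement problem and then reduce crossing minimization to it.

### 4.1 Linear Arrangements

Let $F$ be a graph with positive vertex weights $w$, and write $w(Q)$ for the total weight of a set $Q$. In a tournament $T$ on $V(F)$, a vertex $v\notin\{a,b\}$ *separates* $a$ and $b$ if it belongs to exactly one of $P(a)$ and $P(b)$. Let $d_T(a,b)$ be the total weight of these vertices, and define
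$$\operatorname{cost}(T)=\sum_{ab\in E(F)}d_T(a,b).$$
For a linear order $\pi$, the value $d_\pi(a,b)$ is the weight strictly between $a$ and $b$.

We turn a tournament into a linear order by QuickSort. Choose a pivot $p$ with probability proportional to its weight, recursively order the subtournaments on $P(p)$ and $S(p)$, and concatenate the results with $p$ in between. QuickSort on tournaments was analyzed by Ailon, Charikar, and Newman [2] for feedback arc sets. Ailon and Mohri [3] proved an exact identity for it in bipartite ranking, which is similar in spirit to Claim 5(c) below.

**Lemma 2.** *The order $\pi$ that QuickSort computes from a tournament $T$ satisfies $\mathbb E[d_\pi(a,b)]\le d_T(a,b)$ for all distinct $a,b$.*

*Proof.* Let $V$ be the ground set. Given a run of the algorithm, we associate a prefix $Q^*$ of $\pi$ with every set $Q\subseteq V$. If $V=\emptyset$, then $Q^*=\emptyset$. Otherwise, let $p$ be the first pivot and set
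$$Q^*=\begin{cases}(Q\cap P(p))^*&\text{if }p\notin Q,\\ P(p)\cup\{p\}\cup(Q\cap S(p))^*&\text{if }p\in Q.\end{cases}$$
The stars on the right-hand side refer to the recursive calls on $P(p)$ and $S(p)$, respectively.

**Claim 5.** *The following statements hold.*

- *(a) $\emptyset^*=\emptyset$ and $V^*=V$. If $Q\subseteq R$, then $Q^*\subseteq R^*$.*
- *(b) For every $v$, the set $P(v)^*$ consists of the vertices before $v$ in $\pi$, and $(P(v)\cup\{v\})^*=P(v)^*\cup\{v\}$.*
- *(c) For every fixed $Q$, we have $\mathbb E[w(Q^*)]=w(Q)$.*

*Proof.* We use induction on $|V|$.

(a) The two equalities are immediate. If $p\in R\setminus Q$, then $Q^*\subseteq P(p)\subseteq R^*$. Otherwise both sets enter the same recursive call, and induction applies.

(b) If $p=v$, the statement follows from the equalities in (a). Otherwise, each of $P(v)$ and $P(v)\cup\{v\}$ contains $p$ exactly when $v\in S(p)$. Both sets thus enter the recursive call that contains $v$, and induction applies.

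(c) Condition on the first pivot $p$. If $p\notin Q$, the expectation is $w(P(p)\cap Q)$ by induction. If $p\in Q$, it is
$$w(P(p))+w(p)+w(Q\cap S(p))=w(Q)+w(P(p)\setminus Q).$$
Therefore
$$w(V)\,\mathbb E[w(Q^*)]=w(Q)^2+\sum_{p\in Q}w(p)\,w(P(p)\setminus Q)+\sum_{p\notin Q}w(p)\,w(P(p)\cap Q).$$
A pair $u\in Q$, $v\notin Q$ contributes $w(u)w(v)$ to the first sum if $v\to u$, and to the second sum if $u\to v$. The two sums thus add up to $w(Q)\,w(V\setminus Q)$, and the right-hand side equals $w(Q)\,w(V)$. ∎

Assume without loss of generality that $a\to b$, and let
$$Q=(P(a)\cup\{a\})\cap(P(b)\cup\{b\}),\qquad R=P(a)\cup P(b).$$
Both sets contain $a$, and neither contains $b$. Hence $Q\subseteq R$, and $R\setminus Q$ is the set of vertices that separate $a$ and $b$ in $T$.

By (a) and (b), the prefix $Q^*$ contains no vertex that comes after the earlier of $a$ and $b$ in $\pi$. Likewise, $R^*$ contains every vertex that comes before the later one. So all the vertices between $a$ and $b$ belong to $R^*\setminus Q^*$. Since $Q^*\subseteq R^*$, statement (c) gives
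$$\mathbb E[d_\pi(a,b)]\le w(R)-w(Q)=d_T(a,b).\qquad∎$$

In particular, the minimum cost over all tournaments equals the minimum cost over all linear orders. Variables for pairs are standard in exact methods for ordering problems, where transitivity is imposed by additional constraints; see, e.g., [8]. Lemma 2 allows us to omit these constraints.

**Theorem 3.** *For an $N$-vertex graph with positive integer vertex weights given in unary, finding a linear order of minimum cost admits a randomized $O(\sqrt{\log N})$-approximation.*

*Proof.* For each edge $ab$ and each vertex $v\notin\{a,b\}$, take $w(v)$ copies of the equation $x_{va}=x_{vb}$. A tournament $T$ violates exactly $\operatorname{cost}(T)$ of these equations. Theorem A thus yields a tournament whose cost is $O(\sqrt{\log N})$ times that of an optimal linear order.

By Lemma 2 and Markov's inequality, QuickSort turns it into a linear order of at most twice that cost with probability at least $1/2$. A constant number of repetitions gives the required success probability. ∎

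The MLA problem asks for a bijection $\pi:V(F)\to\{1,\dots,N\}$ minimizing $\operatorname{LA}(\pi)=\sum_{ab\in E(F)}|\pi(a)-\pi(b)|$. With unit weights, $\operatorname{LA}(\pi)=|E(F)|+\operatorname{cost}(\pi)$. This gives the following.

**Corollary 2.** *MLA admits a randomized $O(\sqrt{\log N})$-approximation on $N$-vertex graphs.*

### 4.2 From Crossings to Arrangements

Let $(G,y)$ have two levels. We discard isolated vertices and components that are single edges, since they can be drawn aside. The *core* of $G$ is the subgraph $F$ induced by the vertices of degree at least two, with weights $w(v)=\deg_G(v)$. Every other vertex is a leaf attached to the core.

The next lemma uses medians, as in [15, 31]. Weighting by degrees and removing the leaves make the estimate hold for every graph, with no additive error.

**Lemma 3.** *The following conversions can be performed in polynomial time.*

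- *(i) A linear order $\pi$ of the core yields a level drawing of $(G,y)$ with at most $\operatorname{cost}(\pi)$ crossings.*
- *(ii) A level drawing with $c$ crossings yields a linear order of the core of cost at most $84c$.*

*Proof.* **(i)** Give each core vertex its rank in $\pi$ as its $x$-coordinate. Give each leaf an $x$-coordinate within $1/4$ of that of its neighbor, and draw the edges as segments. Two crossing edges have four distinct ends and overlapping horizontal ranges. Hence one of them is a core edge $ab$, and the other is incident to a core vertex $v$ strictly between $a$ and $b$. Given $ab$ and $v$, there are at most $w(v)$ such crossings.

**(ii)** We may assume that the drawing is straight-line, and that the numbers $s(uv)=x(u)+x(v)$ are distinct for distinct edges $uv$. We repeatedly use the following observation.

$(\ast)$ *If $u$ and $v$ are on the same level, $x(u)<x(v)$, and $s(uu')>s(vv')$, then $uu'$ and $vv'$ cross.*

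For a core vertex $v$, let $h(v)=\lfloor w(v)/2\rfloor$. Note that $w(v)/3\le h(v)\le w(v)-1$. Choose a number $\mu(v)$ such that at least $h(v)$ edges $e$ at $v$ have $s(e)<\mu(v)$, and at least $h(v)$ have $s(e)>\mu(v)$. We call these the *left* and the *right* edges of $v$. The numbers $\mu(v)$ are chosen distinct from each other and from all $s(e)$. Let $\pi$ order the core by $\mu$.

**Claim 6.** *Let $ab$ be a core edge, and let $v\notin\{a,b\}$ be a core vertex with $\mu(a)<\mu(v)<s(ab)$. Then there are at least $h(v)$ edges at $v$ each of which crosses $ab$ or crosses all the left edges of $a$.*

*Proof.* Suppose first that $v$ is on the level of $a$. If $x(a)<x(v)$, then every left edge of $v$ crosses $ab$, by $(\ast)$. If $x(v)<x(a)$, then every right edge of $v$ crosses every left edge of $a$, again by $(\ast)$.

Suppose next that $v$ is on the level of $b$. If $x(b)<x(v)$, then every left edge of $v$ crosses $ab$, by $(\ast)$. So assume $x(v)<x(b)$. Then every edge $vz$ with $x(z)>x(a)$ crosses $ab$, and we are done if all the right edges of $v$ are of this kind.

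Otherwise, some right edge $vz_0$ has $x(z_0)\le x(a)$. Every left edge $au$ of $a$ satisfies $s(au)<s(vz_0)$, and hence $x(u)<x(v)$. Consequently, every edge $vz$ with $x(z)<x(a)$ crosses all the left edges of $a$. Thus all the edges at $v$, except possibly $va$, have the required property. There are at least $w(v)-1\ge h(v)$ of them. ∎

Let $\chi(e,v)$ be the number of edges at $v$ that cross the edge $e$. For a vertex $u$, let $\chi(u,v)$ be the sum of $\chi(e,v)$ over the edges $e$ at $u$. Summing over all edges and vertices of $G$, we have
$$\sum_{e,v}\chi(e,v)=4c\qquad\text{and}\qquad\sum_{u,v}\chi(u,v)=8c.$$

Consider a core edge $ab$ and a core vertex $v$ with $\mu(a)<\mu(v)<\mu(b)$. If $s(ab)>\mu(v)$, then Claim 6 applies. Otherwise its mirror image applies, with $b$ and its right edges in place of $a$ and its left edges. In both cases,
$$\frac{w(v)}3\le h(v)\le\chi(ab,v)+\frac{\chi(a,v)}{h(a)}+\frac{\chi(b,v)}{h(b)}.$$
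We sum this inequality over all such pairs $(ab,v)$. Each core vertex $u$ is incident to at most $3h(u)$ core edges, so $\operatorname{cost}(\pi)/3\le4c+3\cdot8c=28c$. ∎

**Theorem 4.** *LCM admits a randomized $O(\sqrt{\log n})$-approximation on $n$-vertex graphs with two levels.*

*Proof.* By Lemma 3(ii), the core has an order of cost at most $84\operatorname{lcr}(G,y)$. Apply Theorem 3 and then Lemma 3(i). ∎

There is also a reduction in the opposite direction.

**Theorem 5.** *A $\rho$-approximation for LCM on two levels yields an $85\rho$-approximation for MLA, where $\rho$ is evaluated on an instance of polynomially larger size.*

*Proof.* Let $F$ be an instance of MLA with $m\ge1$ edges and optimum $\lambda\ge m$. Put its vertices on one level, and subdivide each edge by a vertex on the other level. Add leaves until each original vertex has degree $M=4m^2$. The core of the resulting level graph $(G,y)$ is the subdivision of $F$.

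An order of the core that induces $\pi$ on $V(F)$ has cost at least $M(\operatorname{LA}(\pi)-m)$. Conversely, take an optimal arrangement of $F$ and insert each subdivision vertex between its two neighbors. This order has cost at most $M(\lambda-m)+4m^2\le M\lambda$, so $\operatorname{lcr}(G,y)\le M\lambda$ by Lemma 3(i).

By Lemma 3(ii), a $\rho$-approximate drawing thus yields an arrangement $\pi$ with $\operatorname{LA}(\pi)\le m+84\rho\lambda\le85\rho\lambda$. ∎

Under the Small Set Expansion Hypothesis, MLA is NP-hard to approximate within any constant [29]. Hence the same holds for LCM on two levels.

### 4.3 Partial Drawings

A polylogarithmic ratio remains achievable when some of the vertices are predrawn.

**Theorem 6.** *Consider an $n$-vertex graph with two levels in which some vertices have prescribed positions. Finding a level drawing with the fewest crossings that respects these positions admits a randomized $O(\log^{3/2}n)$-approximation.*

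*Proof.* Let $A$ and $B$ be the two levels. It suffices to order them consistently with the predrawn vertices.

In a tournament, say that $u$ *dominates* $v$ if $u\to v$ and $P(u)\subseteq P(v)$. We seek tournaments on $A$ and $B$ in which $u$ dominates $v$ whenever $u$ is predrawn to the left of $v$ on the same level. This is expressed by clauses with at most two literals, and we enforce each of them by repeating it $n^5$ times.

Two edges $ab$ and $a'b'$ with four distinct ends, where $a,a'\in A$, *conflict* if the equation $x_{aa'}=x_{bb'}$ is violated. The orders of an optimal drawing, which has $c\le n^4$ crossings, satisfy all the clauses and have at most $c$ conflicts. For large $n$, Theorem A thus yields tournaments that satisfy all the clauses and have $K=O(\sqrt{\log n})\cdot c$ conflicts.

We now describe a recursive procedure. It receives sets $A'\subseteq A$ and $B'\subseteq B$, and a set $E'$ of edges between them. It returns orders of $A'$ and $B'$ in which $u$ precedes $v$ whenever $u$ dominates $v$ in the induced subtournament. If $E'=\emptyset$, it sorts by the number of predecessors in the subtournament. Otherwise it selects an edge $e=ab\in E'$ and defines
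$$A_1=(P(a)\cap A')\cup\{a\},\qquad A_2=\{a\}\cup(S(a)\cap A').$$
The sets $B_1$ and $B_2$ are defined likewise from $b$. For $i=1,2$, the procedure recurses on $A_i$, $B_i$, and the set $E_i(e)$ of edges of $E'\setminus\{e\}$ between them.

By domination, $a$ is last in the order of $A_1$ and first in the order of $A_2$. We glue these two orders at $a$, and we do the same at $b$. The result respects domination. Indeed, domination is inherited by subtournaments; and if $u$ dominates $v$ and no $A_i$ contains both, then $u\in A_1$, since $a\to u$ would imply $a\to v$.

No crossing involves edges from two of the disjoint sets $E_1(e)$, $\{e\}$, and $E_2(e)$. The other edges of $E'$ are those that conflict with $e$. If there are $\kappa(e)$ of them, they take part in at most $\kappa(e)|E'|$ crossings within $E'$.

It remains to select $e$. For two edges $e$ and $f$, at most one of $f\in E_1(e)$ and $e\in E_1(f)$ holds. So every non-empty $X\subseteq E'$ contains an edge $e$ with $|E_1(e)|\le|E'|-|X|/2$. It follows that at most $|E'|/4$ edges have $|E_1(e)|>7|E'|/8$, and the same holds for $E_2(e)$.

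Among the remaining edges, which are at least half of $E'$, we select one with the smallest $\kappa(e)$. Then $\kappa(e)|E'|$ is at most four times the number of conflicts within $E'$. The recursion has depth $O(\log n)$, and the edge sets at each depth are disjoint. The final orders therefore give $O(K\log n)$ crossings. ∎

## 5 General Level Graphs

In this section we show that the exponent in Theorems 1 and 2 is optimal. The *system* of a proper level graph has the literals $x_{uv}$ for distinct vertices $u,v$ on the same level. It has the equation $x_{uv}=x_{u'v'}$ for any two edges $(u,u')$ and $(v,v')$ that join the same two levels and have four distinct ends.

**Theorem B** ([7, 19, 30]). *A proper level graph has a crossing-free level drawing if and only if its system is satisfiable.*

This statement is due to Randerath et al. [30], whose accompanying algorithm turned out to be flawed [17]. We only use the statement. Brückner, Rutter, and Stumpf [7] proved it equivalent to the Hanani–Tutte theorem of Fulek, Pelsmajer, Schaefer, and Štefankovič [19].

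**Theorem 7.** *LCM and UCE admit a randomized $O(n\sqrt{\log n})$-approximation on $n$-vertex graphs.*

*Proof.* By Lemma 1 it suffices to consider LCM. Let $(G,y)$ have $m$ edges, and let $c=\operatorname{lcr}(G,y)$.

If $m\ge4n$, then $c=\Omega(m^3/n^2)$ by the Crossing Lemma [4]. A straight-line level drawing in general position has fewer than $m^2$ crossings. Its ratio is therefore $O(n^2/m)=O(n)$.

Assume that $m<4n$. Subdivide the edges to obtain a proper level graph with $O(n^2)$ vertices. The orders of an optimal drawing violate at most $c$ equations of its system. By Theorem A we find an assignment that violates $K=O(\sqrt{\log n})\cdot c$ equations. For each violated equation, delete an edge of $G$ that contains one of the two edges involved.

The system of the subdivision of the remaining graph is satisfiable. By Theorem B, this graph has a crossing-free level drawing. Such a drawing can be computed [25] and made straight-line [14] in polynomial time. Perturb the $x$-coordinates into general position and insert the deleted edges as segments. Each of them has fewer than $m$ crossings, for a total of at most $Km=O(n\sqrt{\log n})\cdot c$. ∎

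## 6 Conclusions and Open Problems

With prescribed heights, the existence of a crossing-free upward drawing can be tested efficiently. We showed that this tractability extends neither to approximation nor to few crossings as a parameter. For approximation, the border lies between two and three levels.

Three questions remain open.

First, what is the best ratio for two levels? It lies, up to constant factors, between the best ratios for MLA and for Min UnCut. We also do not know whether the additional logarithm for partial drawings is necessary.

Second, guessing the crossings and testing level planarity decides whether $\operatorname{lcr}(G,y)\le c$ in $n^{O(c)}$ time, whereas Theorem 2 only excludes the exponent $o(\sqrt c)$. Which exponent is the right one?

Third, both of our hardness proofs use vertices of large degree. How well can LCM be approximated when the degree and the number of levels are both bounded?
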